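\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{Semiprimitivity for group algebras in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the group algebra of any group over any field of characteristic zero has zero Jacobson radical. This settles the case left open by Amitsur in 1959, that of fields algebraic over $\Q$. The result also holds for group algebras twisted by a two-cocycle whose values are roots of unity.
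\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group and $\F$ a field. The Jacobson radical $J(A)$ of a unital ring $A$ consists of the elements that annihilate every simple $A$-module, and $A$ is called \emph{semiprimitive} if $J(A)=0$. By Maschke's theorem, $\F[G]$ is semiprimitive when $G$ is finite and $\F$ has characteristic zero. The \emph{semiprimitivity problem in characteristic zero} asks whether this is true for every group. Rickart \cite{Ri} gave a positive answer for $\F=\C$, and Amitsur \cite{Am2} did so for every field that is not algebraic over $\Q$. For $\Q$ and its algebraic extensions the answer is known for many classes of groups, such as locally finite, solvable, linear and ordered groups, and free products; see \cite{Vi,Fm} and \cite[Chapter~7]{Pa}. To our knowledge, the general case has remained open.

We show in Theorem~\ref{main} that \emph{$\F[G]$ is semiprimitive for every group $G$ and every field $\F$ of characteristic zero}. In particular, $J(\Q[G])=0$. The proof passes to central quotients, so we have to work with twisted group algebras, and we obtain the same conclusion for every two-cocycle whose values are roots of unity.

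Most of the work concerns amenable groups, which are treated in Theorem~\ref{amenable}. Nakayama's lemma produces a module that is annihilated by the radical, but contains almost invariant subspaces on which torsion elements have the same traces as in the regular representation. We have no bound on the size of the matrices involved. To get around this, we put an almost invariant random vector in radial isotropic position, in the sense of Tyler \cite{Ty}, Barthe \cite{Ba} and Forster \cite{Fo}, and prove two inequalities whose constants do not depend on the matrices. In the limit we get a conjugation invariant random state on the group $C^*$-algebra, an object of the kind studied by Alekseev and Brugger \cite{AB}. The Baum--Connes and $\ell^1$-Bass conjectures, both known for amenable groups \cite{HK,La,BCM}, show that its barycenter is the canonical trace. This forces many conjugates in $G$ to commute, and we show that this cannot happen in a minimal counterexample.

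The paper has six further sections. Section~\ref{prel} collects elementary facts about the radical. In Section~\ref{minimal} we study counterexamples with smallest possible support. Section~\ref{isotropy} contains the finite-dimensional inequalities. The random state is constructed in Section~\ref{states}, and the amenable case is completed in Section~\ref{commuting}. In Section~\ref{general} we deduce the general case, using the characterizations of $C^*$-simplicity from \cite{KK,BKKO,Ha,Ke}.

\section{Preliminaries}\label{prel}

Let $K\subseteq\C$ be the field of algebraic numbers and $\mu\subseteq K$ the group of all roots of unity. Unless otherwise stated, a \emph{two-cocycle} $\sigma$ on $G$ is normalized and $\mu$-valued. The twisted group algebra $K^\sigma[G]$ has a basis $(u_g)_{g\in G}$ with $u_gu_h=\sigma(g,h)u_{gh}$. It has a conjugate-linear involution with $u_g^*=u_g^{-1}$, and a faithful positive trace $\tau$, given by the coefficient of $u_e=1$. The set
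\[
\Gamma=\{\zeta u_g:\zeta\in\mu,\ g\in G\}
\]
is a group, and a central extension of $G$ by $\mu$. For $H\leq G$ we use the \emph{twisted centralizer} of \cite{BO},
\[
C_G^\sigma(H)=\{g\in G: u_gu_h=u_hu_g\text{ for all }h\in H\}.
\]

We will use freely that surjective homomorphisms map radicals into radicals, and that $J(A)M\neq M$ for every finitely generated $A$-module $M\neq0$ (Nakayama's lemma). We also have
\[
J(K^\sigma[G])\cap K^\sigma[H]\subseteq J(K^\sigma[H])\quad\text{for }H\leq G,
\]
since an element of $K^\sigma[H]$ that is invertible in $K^\sigma[G]$ is invertible in $K^\sigma[H]$.

\begin{remark}\label{transcendental}
If $0\neq a\in J(K^\sigma[G])$, then $a^*a$ is transcendental over $K$. Indeed, an algebraic element of the radical is nilpotent, while faithfulness of $\tau$ shows that a nonzero self-adjoint element is not.
\end{remark}

\begin{lemma}\label{central}
Let $D\leq C_G^\sigma(G)$ and $0\neq b\in K^\sigma[G]$. There are a two-cocycle $\sigma'$ on $G/D$ and a surjective $K$-algebra homomorphism $\theta\colon K^\sigma[G]\to K^{\sigma'}[G/D]$ such that $\theta(u_g)\in\mu u_{gD}$ for all $g$, and $\theta(b)\neq0$.
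\end{lemma}

\begin{proof}
The preimage of $D$ in $\Gamma$ is central. Since $\mu$ is divisible, it has the form $\mu\times D'$, and $K^\sigma[D]=K[D']$. Write $b=\sum_i b_iu_{g_i}$, with $0\neq b_i\in K[D']$ and the $g_i$ in distinct cosets of $D$. Finitely generated abelian groups are residually finite, so some character $\eta\colon D'\to\mu$ satisfies $\eta(b_1)\neq0$. The quotient of $\Gamma$ by $\{\eta(d)^{-1}d:d\in D'\}$ is a central extension of $G/D$ by $\mu$. It defines $\sigma'$, and the quotient map extends linearly to the required $\theta$.
\end{proof}

Suppose that $H\leq G$ and $L\leq C_G^\sigma(H)$. Lemma~\ref{central} applies to the group $HL$ and $D=H\cap L$, and $HL/D=H/D\times L/D$. We thus get surjections
\[
\theta\colon K^\sigma[HL]\to A\otimes_K B,
\]
where $A=\theta(K^\sigma[H])$ and $B=\theta(K^\sigma[L])$ are twisted group algebras of $H/D$ and $L/D$. We call them \emph{specializations of $(H,L)$}. Every nonzero element of $K^\sigma[HL]$ survives in some specialization.

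\begin{lemma}\label{tensor}
Let $A,B$ be unital $K$-algebras and assume that $a\otimes b\in J(A\otimes_KB)$. Then:
\begin{itemize}
\item[(i)] $a\in J(A)$ or $b\in J(B)$.
\item[(ii)] $a$ or $b$ is algebraic over $K$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Otherwise there are simple modules $V,W$ and vectors $v\in V$, $w\in W$ with $av\neq0$ and $bw\neq0$. Then $(a\otimes b)(v\otimes w)$ generates $V\otimes W$, contrary to Nakayama's lemma.

(ii) Suppose that both are transcendental. The field $K(s)$ is an injective module over $K[s]$ and over $K[s^{-1}]$. Hence there are linear maps $\phi\colon A\to K(s)$ and $\psi\colon B\to K(s)$ sending $1$ to $1$, with $\phi(aa')=s\phi(a')$ and $\psi(bb')=s^{-1}\psi(b')$. The map $a'\otimes b'\mapsto\phi(a')\psi(b')$ vanishes on $(1-a\otimes b)(A\otimes B)$ but not at $1$. So $1-a\otimes b$ is not invertible, a contradiction.
\end{proof}

\section{Minimal counterexamples}\label{minimal}

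Let $\mathcal C$ be a class of groups closed under subgroups and quotients. A \emph{counterexample in $\mathcal C$} is a triple $(G,\sigma,x)$ with $G\in\mathcal C$ and $0\neq x\in J(K^\sigma[G])$. Recall that a group is \emph{icc} if its nontrivial conjugacy classes are infinite.

\begin{lemma}\label{min-exists}
If there is a counterexample in $\mathcal C$, then there is one for which $S=\supp x$ has the smallest possible size, $S$ contains $e$ and generates $G$, and $G$ is an infinite icc group without proper subgroups of finite index.
\end{lemma}

\begin{proof}
Take $|S|$ minimal. After multiplying $x$ by some $u_g$ and passing to a subgroup, we have $e\in S$ and $G=\langle S\rangle$.

Let $N$ be a normal subgroup of finite index, and let $x_N\neq0$ be the part of $x$ supported in $N$. If $V$ is a simple $K^\sigma[N]$-module, the induced module is semisimple over $K^\sigma[N]$, hence over $K^\sigma[G]$ by Maschke's averaging argument. It is therefore annihilated by $x$, which gives $x_NV=0$. Thus $x_N\in J(K^\sigma[N])$. By minimality $S\subseteq N$, so $N=G$.

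As $G$ is finitely generated, it follows that $G$ is perfect. For $z$ in the center $Z$, the map $g\mapsto u_gu_zu_g^{-1}u_z^{-1}$ is a homomorphism $G\to\mu$, so it is trivial. By Lemma~\ref{central} we may replace $G$ by $G/Z$ and $x$ by a nonzero image $\theta(x)$, whose support is the whole image of $S$ by minimality. The center is now trivial, by Gr\"un's lemma. Since there are no proper subgroups of finite index, $G$ is icc. It is nontrivial because $x$ is not a unit.
\end{proof}

We call such a triple a \emph{minimal counterexample}. For the rest of this section we fix one, and write $R=K^\sigma[G]$ and $J=J(R)$. The next lemma is a relative version of the $\Delta$-methods in \cite{Pa}. Its proof is a dimension count, as in Tamari's proof of the Ore condition \cite{Ta}.

\begin{lemma}\label{elimination}
Let $H_0\leq H\leq G$, with $H$ amenable and $sH_0s^{-1}\subseteq H$ for all $s\in S$. Assume that each $s\in S$ either centralizes $H_0$ or has an infinite $H_0$-conjugacy class. Let $x_0$ be the part of $x$ supported in $C_G^\sigma(H_0)$. Then for every $0\neq b\in R$ there is $a\in K^\sigma[H]$ with $ax_0\in J$ and $ab\neq0$.
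\end{lemma}

\begin{proof}
If $s\in S$ centralizes $H_0$ but is not in $C^\sigma_G(H_0)$, choose $h\in H_0$ with $\Ad u_h(u_s)=\zeta u_s$ and $\zeta\neq1$. The operator $(\Ad u_h-\zeta)/(1-\zeta)$ preserves $J$, fixes $x_0$ and kills $u_s$. Applying all these operators to $x$, we get $x_0+y\in J$, where $Y=\supp y$ consists of $H_0$-conjugates of elements of $S$ with infinite $H_0$-conjugacy class. All such conjugates lie in $HS$, because $hsh^{-1}=h(sh^{-1}s^{-1})s$. If $y=0$, take $a=1$.

Otherwise, choose $\varepsilon>0$ and then $m$ such that
\[
\varepsilon(2|S|+|Y|)<|\supp b|^{-2}\quad\text{and}\quad(1-\varepsilon^{|Y|})^m\leq\varepsilon.
\]
By Neumann's lemma on actions with infinite orbits, there are $h_1,\dots,h_m\in H_0$ such that the sets $Y_j=h_jYh_j^{-1}$ are pairwise disjoint. Their union $Y^+$ lies in $HS$. As $H$ is amenable, there is a finite nonempty $F\subseteq H$ with $|FY^+|\leq2|S||F|$.

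Select each point of $FY^+$ independently with probability $\varepsilon$. For $f\in F$, the probability that none of the sets $fY_j$ is entirely selected is at most $\varepsilon$. Whenever this happens, add $fY_1$ to the selection. Taking expectations, we find a set $Z$ with $|Z|\leq\varepsilon(2|S|+|Y|)|F|$, and indices $j(f)$, such that $fY_{j(f)}\subseteq Z$ for all $f\in F$.

Let $F_1\subseteq F$ be maximal such that the sets $f\supp b$, $f\in F_1$, are pairwise disjoint. Then $|F_1|\geq|F|\,|\supp b|^{-2}>|Z|$. Hence there is a nontrivial relation
\[
\sum_{f\in F_1}\lambda_fu_f\Ad u_{h_{j(f)}}(y)=0.
\]
Set $a=\sum\lambda_fu_f$. Then $ax_0=\sum\lambda_fu_f\Ad u_{h_{j(f)}}(x_0+y)\in J$, and $ab\neq0$ by the choice of $F_1$.
\end{proof}

\begin{definition}
An \emph{admissible system} is a sequence $(\mathcal F_r)_{r\geq0}$ of nonempty families of infinite amenable subgroups of $G$ such that:
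\begin{itemize}
\item each $\mathcal F_r$ is closed under finite intersections and under passing to subgroups of finite index;
\item for each $H\in\mathcal F_{r+1}$ there is $H_0\in\mathcal F_r$ with $sH_0s^{-1}\subseteq H$ for all $s\in S$.
\end{itemize}
Note that $H_0\subseteq H$ in the second condition, since $e\in S$.
\end{definition}

\begin{proposition}\label{system}
Let $(\mathcal F_r)$ be an admissible system. There are an index $r$, a group $H_*\in\mathcal F_r$, and a nonzero $x_0\in R$ supported in $C_G^\sigma(H_*)$, with the following properties.
\begin{itemize}
\item[(i)] If $H\in\mathcal F_r$, $H\subseteq H_*$ and $0\neq b\in R$, then there is $a\in K^\sigma[H]$ with $ax_0\in J$ and $ab\neq0$.
\item[(ii)] Let $H\leq G$ and $\supp x_0\subseteq L\leq C_G^\sigma(H)$. Let $\theta\colon K^\sigma[HL]\to A\otimes B$ be a specialization with $\theta(x_0)\neq0$. If $a\in K^\sigma[H]$ and $ax_0\in J$, then $\theta(a)\in J(A)$.
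\end{itemize}
\end{proposition}

\begin{proof}
Let $S_r$ (resp.\ $S_r'$) be the set of $s\in S$ lying in the centralizer (resp.\ the twisted centralizer) of some member of $\mathcal F_r$. These sets decrease with $r$. Choose $r\geq1$ with $S_{r-1}=S_r$ and $S'_{r-1}=S'_r$. Taking intersections, we find $H_*\in\mathcal F_r$ with $S_r\subseteq C_G(H_*)$ and $S_r'\subseteq C_G^\sigma(H_*)$. Let $x_0$ be the part of $x$ supported in $S_r'$. It is nonzero since $e\in S_r'$.

(i) Take $H_0\in\mathcal F_{r-1}$ as in the definition. Elements of $S_r$ centralize $H_0$. The other elements of $S$ are not in $S_{r-1}$, so their $H_0$-conjugacy classes are infinite. Moreover, $S\cap C_G^\sigma(H_0)=S_r'$. So Lemma~\ref{elimination} applies.

(ii) We have $S_r'\neq S$, since $G$ has trivial center. The support of $\theta(x_0)$ is therefore smaller than $S$, and minimality gives $\theta(x_0)\notin J(B)$. As $\theta(a)\otimes\theta(x_0)\in J(A\otimes B)$, the claim follows from Lemma~\ref{tensor}(i).
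\end{proof}

\begin{corollary}\label{reduction}
If $G$ has an admissible system, then there is a counterexample in the class of amenable groups.
\end{corollary}

\begin{proof}
By (i) there is $a\in K^\sigma[H_*]$ with $0\neq ax_0\in J$. Take a specialization of $(H_*,\langle\supp x_0\rangle)$ in which $ax_0$ survives. By (ii), $0\neq\theta(a)\in J(A)$, and $A$ is a twisted group algebra of a quotient of $H_*$.
\end{proof}

\begin{definition}
A sequence $(z_i)$ of distinct elements of a group $G$ is \emph{conjugate-commuting} if for every $f\in G$ there is $n$ such that $z_i$ commutes with $fz_jf^{-1}$ whenever $n\leq i<j$.
\end{definition}

\begin{corollary}\label{no-sequence}
If $G$ is amenable, then it contains no conjugate-commuting sequence.
\end{corollary}

\begin{proof}
Suppose that $(z_i)$ is one. Let $S^r$ be the set of products of $r$ elements of $S$, and set
\[
H_{r,n}=\langle fz_if^{-1}:f\in S^r,\ i\geq n\rangle.
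\]
Let $\mathcal F_r$ consist of the subgroups of finite index in the groups $H_{r,n}$, $n\geq1$. Since $sH_{r,n}s^{-1}\subseteq H_{r+1,n}$ for $s\in S$, this is an admissible system. Take $r,H_*,x_0$ from Proposition~\ref{system}.

Choose $n_1$ such that $fz_if^{-1}$ commutes with $f'z_jf'^{-1}$ for all $f,f'\in S^r$ and $n_1\leq i<j$. By (i), there is $a_1\in K^\sigma[H_*\cap H_{r,n_1}]$ with $0\neq b:=a_1x_0\in J$. For $n_2$ large, the finite set $T=\supp a_1$ centralizes $H_2=H_*\cap H_{r,n_2}$. By (i) again, there is $a\in K^\sigma[H_2]$ with $ax_0\in J$ and $ab\neq0$.

The automorphisms $\Ad u_t$, $t\in T$, fix $x_0$, preserve $J$, and act diagonally on the basis of $K^\sigma[H_2]$. So each component $a'$ of $a$ in a joint eigenspace satisfies $a'x_0\in J$, and one of them satisfies $a'b\neq0$. Replace $a$ by $u_h^{-1}a'$, where $h\in\supp a'$. Then $a$ is fixed by these automorphisms. Hence $H=\langle\supp a\rangle$ and $L=\langle T,\supp x_0\rangle$ satisfy $L\leq C_G^\sigma(H)$.

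Take a specialization $\theta$ of $(H,L)$ with $\theta(ab)\neq0$. Then $\theta(x_0)\neq0$, so $\bar a=\theta(a)$ is a nonzero element of $J(A)$ by (ii). Since $b\in J\cap K^\sigma[L]$, the nonzero element $\bar b=\theta(b)$ lies in $J(B)$, and $1\otimes\bar b\in J(A\otimes B)$. Thus $\bar a^*\bar a\otimes\bar b^*\bar b\in J(A\otimes B)$. Both factors are transcendental by Remark~\ref{transcendental}, contrary to Lemma~\ref{tensor}(ii).
\end{proof}

\section{Isotropy and almost invariant random vectors}\label{isotropy}

Let $V$ be a complex vector space of dimension $n$, and set $\tr=\frac1n\Tr$. Given an inner product on $V$, linear in the first variable, we write $\widehat w=w/\|w\|$ for $w\neq0$. A random vector $v$ in $V\setminus\{0\}$ is \emph{$\delta$-isotropic} if
\[
\big|\E\langle X\widehat v,\widehat v\rangle-\tr X\big|\leq\delta\|X\|\quad\text{for every operator $X$ on }V.
\]
We write $d(v,w)=\sup_B|\P(v\in B)-\P(w\in B)|$ for the total variation distance between the laws of $v$ and $w$. A \emph{Gaussian measure} on a subspace $U$ is a probability measure with density proportional to $e^{-\|w\|^2}$, for some inner product on $U$.

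The first lemma is a variant of the existence results in \cite{Ty,Ba,Fo}.

\begin{lemma}\label{position}
Let $0<\varepsilon<1$ and $c+1\leq\varepsilon n$. Assume that the law of $v$ is a finite convex combination of Gaussian measures on subspaces of codimension $c$. Then $v$ is $2\varepsilon$-isotropic for some inner product on $V$.
\end{lemma}

\begin{proof}
Fix an auxiliary inner product. For a positive invertible operator $P$ with eigenvalues $p_1\geq\dots\geq p_n$, set
\[
\Phi(P)=(1-\varepsilon)\,\E\log\langle Pv,v\rangle+\varepsilon\log\Tr P-\tfrac1n\log\det P.
\]
The compression of $P$ to a subspace $U$ of codimension $c$ has a unit eigenvector $w$ with eigenvalue at least $p_{c+1}$. On $U$ we then have $\langle Pv,v\rangle\geq p_{c+1}|\langle v,w\rangle|^2$. Hence $\E\log\langle Pv,v\rangle\geq\log p_{c+1}-C$, with $C\geq0$ independent of $P$. Using $\det P\leq p_1^c\,p_{c+1}^{n-c-1}p_n$, we get
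\[
\Phi(P)\geq\Big(\varepsilon-\frac{c+1}n\Big)\log\frac{p_1}{p_{c+1}}+\frac1n\log\frac{p_1}{p_n}-C\geq\frac1n\log\frac{p_1}{p_n}-C.
\]
Since $\Phi$ is invariant under scaling, it attains its minimum at some $P$. Let $\varrho$ be the expectation of the orthogonal projection onto $\C P^{1/2}v$. Differentiating $\Phi(P^{1/2}(1+tX)P^{1/2})$ at $t=0$, for $X$ self-adjoint, gives
\[
(1-\varepsilon)\varrho+\varepsilon P/\Tr P=\tfrac1n1.
\]
So $\varrho-\frac1n1$ has trace norm at most $2\varepsilon$, and $\langle P\cdot,\cdot\rangle$ is the required inner product.
\end{proof}

For an invertible operator $a$ and $w\neq0$, set
\[
Q_a=(1+a^*a)^{-1},\qquad q_a(w)=\frac{\|w\|^2}{\|w\|^2+\|aw\|^2},
\]
\[
\Delta_a(w)=\|(Q_a-q_a(w))\widehat w\|^2+\|a(Q_a-q_a(w))\widehat w\|^2.
\]
It will be essential that the next two estimates involve neither $n$ nor the norms of the operators.

\begin{lemma}\label{eigen}
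We have $0\leq\Delta_a\leq1$. If $v$ is $\delta$-isotropic and $d(av,v)\leq\delta$, then $\E\Delta_a(v)\leq3\delta$.
\end{lemma}

\begin{proof}
If $Q$ is positive and invertible and $q=\langle Q^{-1}\widehat w,\widehat w\rangle^{-1}$, then expanding gives
\begin{equation}\label{expand}
\langle Q^{-1}(Q-q)\widehat w,(Q-q)\widehat w\rangle=\langle Q\widehat w,\widehat w\rangle-q.
\end{equation}
Thus $\Delta_a(w)=\langle Q_a\widehat w,\widehat w\rangle-q_a(w)\leq1$. The singular values of $a^{-1}$ are the inverses of those of $a$, so $\tr Q_a+\tr Q_{a^{-1}}=1$. Also $q_a(w)+q_{a^{-1}}(aw)=1$, so $\E q_a(v)+\E q_{a^{-1}}(v)\geq1-\delta$. Therefore
\[
\E\Delta_a(v)+\E\Delta_{a^{-1}}(v)\leq(1+2\delta)-(1-\delta)=3\delta.\qedhere
\]
\end{proof}

\begin{lemma}\label{finite-order}
Let $b^m=1$, where $m\geq2$. If $v$ is $\delta$-isotropic and $d(b^jv,v)\leq\delta$ for all $j$, then
\[
\bigg|\E\,\frac{\langle bv,v\rangle}{\sum_{j=0}^{m-1}\|b^jv\|^2}-\frac{\tr b}m\bigg|\leq\delta+\sqrt{2\delta}.
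\]
\end{lemma}

\begin{proof}
Set $Q=(\sum_jb^{*j}b^j)^{-1}$ and $q(w)=\|w\|^2/\sum_j\|b^jw\|^2$. From $b^*Q^{-1}b=Q^{-1}$ we get $bQb^*=Q$. Hence, for $l=0,1$,
\[
\tr b^l=\sum_j\tr(b^lQb^{*j}b^j)=\sum_j\tr(b^lb^jQb^{*j})=m\tr(b^lQ).
\]
Since $\sum_jq(b^jw)=1$, we have $\E q(v)\geq\frac1m-\delta$. Using $b^*b\leq Q^{-1}$ and \eqref{expand}, we get
\[
\E\|b(Q-q(v))\widehat v\|^2\leq\E\langle Q\widehat v,\widehat v\rangle-\E q(v)\leq2\delta.
\]
So $\E\big(q(v)\langle b\widehat v,\widehat v\rangle\big)$ is within $\sqrt{2\delta}$ of $\E\langle bQ\widehat v,\widehat v\rangle$. The latter is within $\delta$ of $\tr(bQ)=\frac1m\tr b$, because $Qb^*bQ\leq Q\leq1$.
\end{proof}

\section{The radical and random states}\label{states}

In this section $G$ is a countably infinite amenable group, $R=K^\sigma[G]$ and $J=J(R)$. Then $\Gamma$ is countable and amenable, and we write $\dot g$ for the image in $G$ of $g\in\Gamma$. The algebra $R$ is dense in the twisted group $C^*$-algebra $C^*(G,\sigma)$. The states of $C^*(G,\sigma)$ correspond to the positive definite functions $\chi$ on $\Gamma$ with $\chi(\zeta)=\zeta$ for $\zeta\in\mu$.

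\begin{definition}
A state $\chi$ on $C^*(G,\sigma)$ is \emph{self-centralizing} if $\chi\circ\Ad u_g=\chi$ whenever $\chi(u_g)\neq0$.
\end{definition}

These states form a compact metrizable space $X$, on which $G$ acts by conjugation. We will show that a nonzero radical gives a nontrivial invariant probability measure on $X$.

\begin{lemma}\label{flag}
Let $F\subseteq G$ be finite. There is a $\C\otimes_KR$-module annihilated by $J$, with subspaces $V(E)$, $E\subseteq F$, increasing with $E$, such that for all $g\in\Gamma$:
\begin{itemize}
\item[(i)] $\dim V(E)=|E|$.
\item[(ii)] If $\dot gE\subseteq F$, then $gV(E)=V(\dot gE)$.
\item[(iii)] If $\dot gE=E$ and $\dot g\neq e$, then $g$ has trace zero on $V(E)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $W(E)$ be the $K$-span of $\{u_f:f\in E\}$. Define
\[
W_0=W(F),\qquad N_l=RW_l,\qquad W_{l+1}=W(F)\cap JN_l.
\]
Since $N_{l+1}\subseteq JN_l$, we have $W(F)\cap N_l=W_l$ for all $l$, and so $W_{l+1}\subseteq W_l$. If $W_{l+1}=W_l$, then $N_l=JN_l$, and $W_l=0$ by Nakayama's lemma. Hence $W_l=0$ for large $l$.

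In the module $\bigoplus_lN_l/JN_l$, take the direct sum of the images of the spaces $W(E)\cap N_l$. This is the associated graded space of $W(E)$ for the filtration $(W(E)\cap W_l)_l$. Since the $N_l$ are left ideals, (i)--(iii) follow from the corresponding properties of $W(E)$. Now extend scalars to $\C$.
\end{proof}

\begin{proposition}\label{random-state}
Assume that $J\neq0$. Then there is an invariant probability measure $\nu$ on $X$ such that:
\begin{itemize}
\item[(i)] $\int\chi(u_g)\,d\nu(\chi)=0$ for every $g\neq e$ of finite order.
\item[(ii)] $\int|\chi(u_g)|\,d\nu(\chi)>0$ for some $g\neq e$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: random vectors.} Let $(D_i)$ be an increasing sequence of finite sets with union $G$, and $(T_i)$ a left F\o lner sequence, with $e\in D_i\cap T_i$. For $i\geq2$, choose a finite set $E_i$ such that $F_i=D_iT_iE_i$ satisfies
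\[
|F_i|-|E_i|+1\leq|F_i|/i.
\]
Apply Lemma~\ref{flag} to $F_i$, and set $V_i=V(F_i)$. Let $v_i=u_tw$, where $t$ is uniform in $T_i$ and $w$ is an independent Gaussian vector in $V(E_i)$. By Lemma~\ref{position}, we may give $V_i$ an inner product for which $v_i$ is $(2/i)$-isotropic.

Fix $g\in\Gamma$. For large $i$ we have $gv_i\in V_i$. Since Gaussian measures are $\mu$-invariant,
\[
d(gv_i,v_i)\leq|\dot gT_i\mathbin{\triangle}T_i|/|T_i|\longrightarrow0.
\]

\emph{Step 2: passing to the limit.} For $g,h\in\Gamma$, consider the random variables
\[
k(g,h)=\langle\widehat{gv_i},\widehat{hv_i}\rangle,\qquad\rho(g,h)=\|gv_i\|/\|hv_i\|,
\]
which we set equal to $1$ unless $\dot g,\dot h\in D_i$. They define a probability measure on the compact metrizable space $\Omega=(\overline{\mathbb D}\times[0,\infty])^{\Gamma\times\Gamma}$, where $\overline{\mathbb D}$ is the closed unit disc. Along a subsequence these measures converge to some $\P$. By Step~1, $\P$ is invariant under the shifts $\Theta_l$, $l\in\Gamma$, which replace $k(g,h)$ and $\rho(g,h)$ by $k(gl,hl)$ and $\rho(gl,hl)$.

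The following conditions are closed, so they hold $\P$-almost surely. The kernel $k$ is positive definite. For $\zeta\in\mu$ we have $k(\zeta g,g)=\zeta$ and $\rho(\zeta g,g)=1$. Further, $\rho(h,g)=\rho(g,h)^{-1}$, and $\rho(g,l)=\rho(g,h)\rho(h,l)$ unless the two factors are $0$ and $\infty$.

Write $\rho(g)=\rho(g,1)$. We claim that almost surely, for all $g,t\in\Gamma$,
\begin{align}
k(g,1)\neq0&\ \Longrightarrow\ \rho(tg,g)=\rho(t),\label{P1}\\
\rho(tg,g)=\rho(t)\in(0,\infty)&\ \Longrightarrow\ k(tg,t)=k(g,1).\label{P2}
\end{align}
Extend the restriction of $t$ to $V(F_i\cap\dot t^{-1}F_i)$ to an invertible operator $a$ on $V_i$. Write $v=v_i$, $Q=Q_a$ and $q=q_a$. For large $i$ we have $av=tv$ and $agv=tgv$. Lemma~\ref{eigen} and Step~1 show that $\E\Delta_a(v)$ and $\E\Delta_a(gv)$ tend to zero. With $\approx$ meaning that the difference tends to zero in mean, we get
\[
q(gv)\,k(g,1)\approx\langle Q\widehat{gv},\widehat v\rangle=\langle\widehat{gv},Q\widehat v\rangle\approx q(v)\,k(g,1).
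\]
Here $q(gv)=(1+\rho(tg,g)^2)^{-1}$ and $q(v)=(1+\rho(t)^2)^{-1}$ are continuous functions on $\Omega$. So the two ends are equal $\P$-almost surely, which proves \eqref{P1}. Next, let $\gamma(r)=r/(1+r^2)$, a continuous function on $[0,\infty]$. We have $q(w)\,a\widehat w=\gamma(\|aw\|/\|w\|)\,\widehat{aw}$ and $Qa^*aQ=Q-Q^2$. Hence
\[
\gamma(\rho(tg,g))\,\gamma(\rho(t))\,k(tg,t)\approx\langle aQ\widehat{gv},aQ\widehat v\rangle=\langle\widehat{gv},(Q-Q^2)\widehat v\rangle\approx\gamma(\rho(t))^2\,k(g,1).
\]
This proves \eqref{P2} in the same way.

\emph{Step 3: the random state.} Let $\mathcal B$ be the $\sigma$-algebra generated by the variables $\rho(g)$, $g\in\Gamma$. The set
\[
\Lambda=\{h\in\Gamma:0<\rho(h)<\infty\text{ and }\rho(th)=\rho(t)\rho(h)\text{ for all }t\in\Gamma\}
\]
is a $\mathcal B$-measurable random subgroup of $\Gamma$ containing $\mu$. We have
\begin{equation}\label{pattern}
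\rho(th,h)=\rho(t)\quad\text{for }h\in\Lambda,\ t\in\Gamma.
\end{equation}
Moreover, \eqref{P1} gives
\begin{equation}\label{in-Lambda}
k(g,1)\neq0\ \text{ and }\ 0<\rho(g)<\infty\ \Longrightarrow\ g\in\Lambda.
\end{equation}
Set $\phi(g)=k(g,1)$ for $g\in\Lambda$, and $\phi(g)=0$ otherwise. By \eqref{P2} and \eqref{pattern}, $k(g,h)=\phi(h^{-1}g)$ for $g,h\in\Lambda$. So $\phi$ is positive definite on $\Lambda$, hence on $\Gamma$. Thus
\[
\chi(g)=\E(\phi(g)\mid\mathcal B)
\]
defines a random state on $C^*(G,\sigma)$, which vanishes on $\Gamma\setminus\Lambda$.

Fix $h\in\Gamma$, and let $B\in\mathcal B$ be contained in the event $\{h\in\Lambda\}$. By \eqref{pattern}, the shifts $\Theta_h$ and $\Theta_{h^{-1}}$ do not change the values $\rho(t)$ at points of $B$. So $\Theta_hB=B$ up to a null set, and $\phi(g)\circ\Theta_h=\phi(h^{-1}gh)$ on $B$. Invariance of $\P$ gives $\int_B\phi(g)\,d\P=\int_B\phi(h^{-1}gh)\,d\P$. Hence $\chi(g)=\chi(h^{-1}gh)$ almost surely on $\{h\in\Lambda\}$. This shows that $\chi\in X$ almost surely.

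\emph{Step 4: elements of finite order.} Let $g\in\Gamma$, with $\dot g\neq e$ of finite order. Then $g^m=1$ for some $m\geq2$. For large $i$, the $\dot g$-invariant set $E=\bigcap_j\dot g^jF_i$ contains $T_iE_i$. Let $b$ act as $g$ on $V(E)$ and as the identity on a complement in $V_i$. Then $b^m=1$ and $b^jv_i=g^jv_i$, and $|\tr b|\leq1/i$ by Lemma~\ref{flag}(iii). Lemma~\ref{finite-order} gives, in the limit,
\[
\E\,\frac{\rho(g)\,k(g,1)}{1+\sum_{j=1}^{m-1}\rho(g^j)^2}=0.
\]
Here the integrand is continuous on $\Omega$, with value $0$ when the denominator is infinite. If $k(g,1)\neq0$, then $\rho(g^{j+1},g)=\rho(g^j)$ by \eqref{P1}, and induction gives $\rho(g^j)=\rho(g)^j$ for $j\geq1$. Since $g^m=1$, this forces $\rho(g)=1$, and $g\in\Lambda$ by \eqref{in-Lambda}. The integrand is therefore $\phi(g)/m$ almost surely. Thus $\E\chi(g)=0$.

\emph{Step 5: nontriviality.} Let $0\neq x=\sum_{s\in\Sigma}c_ss\in J$, where $\Sigma\subseteq\Gamma$ maps bijectively onto $S=\supp x$. We have $xv_i=0$. Taking the inner product with $s_0v_i$, where $s_0\in\Sigma$, gives
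\[
\sum_{s\in\Sigma}c_s\,\rho(s,s_0)\,k(s,s_0)=0
\]
for large $i$. The set where all $\rho(s,s_0)$ are finite and this identity fails is open, so it is $\P$-null. Also, almost surely some $s_0$ satisfies $\rho(s,s_0)\leq1$ for all $s\in\Sigma$, as this condition is closed. By shift invariance, there is $s_0\in\Sigma$ such that the event
\[
B=\{\rho(ss_0^{-1})\leq1\text{ for all }s\in\Sigma\}\in\mathcal B
\]
has probability at least $1/|S|$, and $\sum_sc_s\rho(ss_0^{-1})k(ss_0^{-1},1)=0$ on $B$. By \eqref{in-Lambda}, we may replace $k(\cdot,1)$ by $\phi$ in this sum. Conditioning on $\mathcal B$, we get
\[
\sum_{s\in\Sigma}c_s\,\rho(ss_0^{-1})\,\chi(ss_0^{-1})=0\quad\text{on }B.
\]
The term with $s=s_0$ equals $c_{s_0}$. The same argument applies to each conjugate $u_txu_t^{-1}$ of $x$, and we conclude that
\begin{equation}\label{lower}
\sum_{g\in SS^{-1}\setminus\{e\}}\E|\chi(u_{tgt^{-1}})|\geq\frac{\min_s|c_s|}{|S|\max_s|c_s|}\quad\text{for all }t\in G.
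\end{equation}

The probability measures on $X$ satisfying (i) and \eqref{lower} form a compact convex $G$-invariant set. It contains the law of $\chi$, so it has a fixed point $\nu$ by amenability.
\end{proof}

To control elements of infinite order we need two results about a countable amenable group $\Gamma$.
\begin{itemize}
\item The map $K_0(\ell^1(\Gamma))\to K_0(C^*(\Gamma))$ is surjective. Indeed, the Baum--Connes assembly map factors through it \cite{La}, and is surjective by Higson and Kasparov \cite{HK}.
\item For an idempotent $p\in M_n(\ell^1(\Gamma))$, the coefficients of $\sum_jp_{jj}$ sum to zero over every conjugacy class of elements of infinite order. This is the $\ell^1$-Bass conjecture, proved for these groups by Berrick, Chatterji and Mislin \cite[Theorems~1.3 and~1.4]{BCM} using \cite{La}.
\end{itemize}
Together they show that two tracial states on $C^*(\Gamma)$ that agree on the elements of $\Gamma$ of finite order agree on all projections.

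\begin{lemma}\label{unique}
Assume that $G$ is icc and $J\neq0$. If $\tau'$ is a tracial state on $C^*(G,\sigma)$ with $\tau'(u_g)=0$ for all $g\neq e$ of finite order, then $\tau'=\tau$.
\end{lemma}

\begin{proof}
Let $p_n\in C^*(\Gamma)$ be the central projection on which each $\zeta\in\mu$ with $\zeta^{n!}=1$ acts as the scalar $\zeta$. The image of $a\in C^*(\Gamma)$ in the quotient $C^*(G,\sigma)$ has norm $\lim_n\|p_na\|$. If $a$ is a self-adjoint lift of a projection, then $p_na$ is almost a projection for large $n$. So projections lift, by functional calculus. The pullbacks of $\tau$ and $\tau'$ agree on the elements of $\Gamma$ of finite order. Hence $\tau$ and $\tau'$ agree on all projections of $C^*(G,\sigma)$.

If $y\in J$ is self-adjoint, then $\lambda-y$ is invertible for every rational $\lambda\neq0$. So the spectrum of $y$ is totally disconnected, and $y$ is a limit of linear combinations of projections. Thus $\tau'(y)=\tau(y)$. The involution preserves $J$, so $\tau'=\tau$ on the closure $I$ of $J$, which is a nonzero ideal of $C^*(G,\sigma)$.

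Since $G$ is icc, the GNS representation of $\tau$ generates a factor \cite{Kl}. An approximate unit $(e_n)$ of $I$ therefore converges strongly to $1$ in it. For $a\geq0$ we get
\[
\tau'(a)\geq\tau'(a^{1/2}e_na^{1/2})=\tau(a^{1/2}e_na^{1/2})\longrightarrow\tau(a).
\]
As both are states, $\tau'=\tau$.
\end{proof}

The barycenter of an invariant probability measure on $X$ is a tracial state, so we obtain:

\begin{corollary}\label{barycenter}
If $G$ is icc and $J\neq0$, then there is an invariant probability measure $\nu$ on $X$ with barycenter $\tau$ such that $\int|\chi(u_g)|^2\,d\nu(\chi)>0$ for some $g\neq e$.
\end{corollary}

\section{Semiprimitivity and amenable groups}\label{commuting}

We now show that a measure as in Corollary~\ref{barycenter} forces some products of conjugates of $g$ to be unchanged under a permutation of the factors. Commutation is then extracted from such an identity, in the spirit of the theory of rewritable groups \cite{Bl}.

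\begin{proposition}\label{sequence}
Let $G$ be a finitely generated amenable icc group without proper subgroups of finite index. Let $\nu$ be an invariant probability measure on $X$ with barycenter $\tau$, and assume that $c=\int|\chi(u_g)|^2\,d\nu(\chi)>0$ for some $g\neq e$. Then $G$ contains a conjugate-commuting sequence.
\end{proposition}

\begin{proof}
For $h\in G$, define a contraction $Y_h\in C(X,C^*(G,\sigma))$ by $Y_h(\chi)=\overline{\chi(u_h)}\,u_h$. Let $\mathcal A$ be the $C^*$-algebra generated by these elements, and set
\[
\psi(a)=\int\chi(a(\chi))\,d\nu(\chi),\qquad a\in\mathcal A.
\]
Since $\chi$ is self-centralizing, $Y_h(\chi)$ lies in the centralizer of $\chi$. Hence $\psi$ is a tracial state. The formula $\alpha_t(a)(\chi)=u_t\,a(\chi\circ\Ad u_t)\,u_t^*$ defines a $\psi$-preserving action of $G$, with $\alpha_t(Y_h)=Y_{tht^{-1}}$. We work in the finite von Neumann algebra $\mathcal N$ generated by $\mathcal A$ in the GNS representation of $\psi$.

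By Malcev's theorem, finitely generated linear groups are residually finite. So every finite-dimensional unitary representation of $G$ is trivial, and every unitary representation without nonzero invariant vectors is weakly mixing. This applies to the direct sum of the orthogonal complement of the invariant vectors in $L^2(\mathcal N)$ and $\ell^2(g^G)$, where $g^G$ is the conjugacy class of $g$. Choose a sequence $(t_i)$ along which this representation tends weakly to zero, and set $g_i=t_igt_i^{-1}$. After passing to a subsequence, the $g_i$ are distinct. The elements $Y_{g_i}$ converge weakly to the projection $B$ of $Y_g$ onto the invariant vectors. As they are contractions, $B\in\mathcal N$ and the convergence is ultraweak. Since $B$ is invariant,
\begin{equation}\label{weak-limit}
Y_{fg_if^{-1}}\longrightarrow B\ \text{ ultraweakly for every }f\in G,\qquad\text{and}\quad\psi(B)=c.
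\end{equation}

\emph{Claim.} For every $f\in G$ and every infinite set $I$ of indices, there are $i<i'<j<j'$ in $I$ such that $g_{i'}g_i^{-1}$ commutes with $fg_{j'}g_j^{-1}f^{-1}$.

Choose $m$ with $m!>4c^{-4m}$. Given $i_1<\dots<i_m<j_1<\dots<j_m$ in $I$, set
\[
w_p=g_{i_p},\qquad y_p=fg_{j_p}f^{-1},\qquad b_p=y_pw_p^{-1}.
\]
For a permutation $\pi$ of $\{1,\dots,m\}$, set $b_\pi=b_{\pi(1)}\cdots b_{\pi(m)}$ and
\[
\beta_\pi=\psi\big(Y_{y_{\pi(1)}}Y_{w_{\pi(1)}}^*\cdots Y_{y_{\pi(m)}}Y_{w_{\pi(m)}}^*\big).
\]
By Ramsey's theorem, we may shrink $I$ so that the set of pairs $(\pi,\pi')$ with $b_\pi=b_{\pi'}$ does not depend on the indices.

Each index occurs exactly once in $\beta_\pi$. Let the indices tend to infinity one at a time, starting with the largest. By \eqref{weak-limit}, the iterated limit of every $\beta_\pi$ is
\[
\psi((BB^*)^m)\geq|\psi(B)|^{2m}=c^{2m}.
\]
So we can choose indices with $|\beta_\pi|\geq c^{2m}/2$ for all $\pi$. For these indices, define
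\[
\ell(a)=\int\chi(a)\prod_{p=1}^m\overline{\chi(u_{y_p})}\,\chi(u_{w_p})\,d\nu(\chi),\qquad a\in C^*(G,\sigma).
\]
Then $|\ell(u_{b_\pi})|=|\beta_\pi|$. On the other hand, $|\ell(a)|^2\leq\int\chi(a^*a)\,d\nu=\tau(a^*a)$, and so $\sum_{h\in G}|\ell(u_h)|^2\leq1$. Hence the $b_\pi$ take at most $4c^{-4m}<m!$ values. It follows that there are $\pi\neq\pi'$ such that $b_\pi=b_{\pi'}$ for \emph{all} increasing choices of indices in $I$.

Regard the two sides as words in the letters $b_p$, and cancel their longest common suffix. For each remaining letter $b_p$, the identity has the form
\[
U_1b_pW_1=U_2b_pW_2.
\]
Choose $p$ so that the total length of $W_1$ and $W_2$ is minimal. Then $W_1$ and $W_2$ have no letter in common, and they are not both empty. By symmetry, we may assume that $W_1$ begins with a letter $b_q$. With $W=W_1W_2^{-1}$, the identity reads
\[
w_p^{-1}Ww_p=y_p^{-1}U_1^{-1}U_2\,y_p,
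\]
and neither $W$ nor the right-hand side depends on $i_p$.

Choose the indices with gaps in $I$, so that $i_p$ and $j_q$ can be increased to $i'$ and $j'$ without changing the order. Comparing the identities for $i_p$ and $i'$, we see that $z=g_{i'}g_{i_p}^{-1}$ commutes with $W$. The same holds after replacing $j_q$ by $j'$, which changes $W$ to $fg_{j'}g_{j_q}^{-1}f^{-1}W$. So $z$ commutes with $fg_{j'}g_{j_q}^{-1}f^{-1}$. This proves the claim.

By the claim and Ramsey's theorem, for each $f$, every infinite set of indices has an infinite subset in which all increasing quadruples satisfy this commutation relation. A diagonal argument gives a subsequence for which, for each $f$, this holds for all quadruples of sufficiently large indices. Thinning it further, we may assume that the elements $z_i=g_{2i}g_{2i-1}^{-1}$ are distinct. They form a conjugate-commuting sequence.
\end{proof}

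\begin{theorem}\label{amenable}
If $G$ is amenable, then $K^\sigma[G]$ is semiprimitive for every two-cocycle $\sigma$.
\end{theorem}

\begin{proof}
Otherwise, Lemma~\ref{min-exists} gives a minimal counterexample in the class of amenable groups. By Corollary~\ref{barycenter} and Proposition~\ref{sequence}, its group contains a conjugate-commuting sequence. This contradicts Corollary~\ref{no-sequence}.
\end{proof}

\section{Semiprimitivity and $C^*$-simplicity}\label{general}

A group $G$ is \emph{$C^*$-simple} if its reduced $C^*$-algebra is simple. Let $\lambda$ be the left regular representation and $\partial_FG$ the Furstenberg boundary, on which $G$ acts minimally and strongly proximally. We use the following results.
\begin{itemize}
\item Point stabilizers in $\partial_FG$ are amenable, and $G$ is $C^*$-simple if the action is topologically free; see \cite{KK} and \cite[Proposition~2.7 and Theorem~3.1]{BKKO}.
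\item If $G$ is $C^*$-simple, $a\in C_r^*(G)$ has canonical trace zero, and $\varepsilon>0$, then there are $t_1,\dots,t_n\in G$ with $\|\frac1n\sum_j\lambda(t_j)a\lambda(t_j)^*\|<\varepsilon$; see \cite{Ha,Ke}.
\end{itemize}
The idea of using nonamenability to build matrices whose action on finitely supported vectors has little cancellation is due to Bartholdi \cite{Bt}.

\begin{proposition}\label{simple}
If $G$ is infinite and $C^*$-simple, then $K^\sigma[G]$ is semiprimitive.
\end{proposition}

\begin{proof}
Let $R=K^\sigma[G]$, and suppose that $0\neq x\in J(R)$. After translating $x$, we may assume that $e\notin\supp x$. Fix $h\in\supp x$, and set $T=\{e\}\cup\supp x$ and $D=T^{-1}T\setminus\{e\}$. Choose $t_1,\dots,t_n$ with
\begin{equation}\label{powers}
\Big\|\frac1n\sum_{j=1}^n\sum_{d\in D}\lambda(t_jdt_j^{-1})\Big\|<\frac14.
\end{equation}
Choose linear forms $\alpha_j(\xi)=\sum_l\alpha_{jl}\xi_l$ on $K^n$ such that any $n$ of the $2n$ forms $\xi_1,\dots,\xi_n,\alpha_1,\dots,\alpha_n$ are linearly independent. The matrix
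\[
A=1+\big(\alpha_{jl}\,u_{t_j}xu_{t_j}^{-1}\big)_{j,l}
\]
is invertible, because $J(M_n(R))=M_n(J(R))$. So there is a column $v\in R^n$ with $Av=(1,0,\dots,0)^{\mathsf T}$. Write $v=\sum_{y\in Y}v(y)u_y$, with $0\neq v(y)\in K^n$ and $Y$ finite and nonempty.

Testing \eqref{powers} on the indicator function of $Y$, we find $y\in Y$ such that $t_jDt_j^{-1}y\cap Y=\emptyset$ for more than $3n/4$ indices $j$. For such $j$, the $j$th entry of $Av$ has coefficient $v(y)_j$ at $y$, and its coefficient at $t_jht_j^{-1}y$ is a nonzero multiple of $\alpha_j(v(y))$. This gives more than $3n/2$ coefficients, of which at most $n-1$ vanish. So $Av$ has more than one nonzero coefficient, a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a group and $\F$ a field of characteristic zero. Then $\F[G]$ is semiprimitive. More generally, $\F^\sigma[G]$ is semiprimitive for every two-cocycle $\sigma$ whose values are roots of unity in $\F$.
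\end{theorem}

\begin{proof}
First let $\F=K$. If the statement fails, there is a minimal counterexample $(G,\sigma,x)$ in the class of all groups. By Proposition~\ref{simple}, $G$ is not $C^*$-simple. So some $g\neq e$ fixes a nonempty open set $U\subseteq\partial_FG$ pointwise. By minimality and strong proximality of the action, every finite subset of $\partial_FG$ can be moved into $U$. Hence the pointwise stabilizer of every nonempty finite subset is a nontrivial amenable group.

These stabilizers are infinite. Indeed, a finite one of smallest order would be contained in all the others. It would then be the kernel of the action, whereas an icc group has no nontrivial finite normal subgroup.

For every $r$, let $\mathcal F_r$ consist of the subgroups of finite index in these stabilizers. This family is closed under conjugation and finite intersections, so we get an admissible system. Corollary~\ref{reduction} now contradicts Theorem~\ref{amenable}.

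For general $\F$, let $\F_0$ be the subfield generated by the values of $\sigma$, and embed it in $K$. For algebras over fields of characteristic zero, semiprimitivity descends along algebraic extensions of scalars and is preserved by all extensions of scalars; see \cite{Am1} and \cite[Chapter~7]{Pa}. Hence it passes from $K^\sigma[G]$ to $\F_0^\sigma[G]$, and then to $\F^\sigma[G]$.
\end{proof}

The assumption on the values of $\sigma$ provides the positive involution used throughout the proof, and we do not know if it can be removed.

\begin{question}
Let $\F$ be a field of characteristic zero. Is $\F^\sigma[G]$ semiprimitive for every group $G$ and every two-cocycle $\sigma\colon G\times G\to\F^\times$?
\end{question}

\end{document}
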